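\documentclass{lmcs}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\ML}{\mathsf{ML}}
\newcommand{\muML}{\mu\mathsf{ML}}
\newcommand{\PDL}{\mathsf{PDL}}
\newcommand{\DPDL}{\Delta\mathsf{PDL}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Ans}{\mathrm{Ans}}
\newcommand{\Sgn}{\mathrm{Sgn}}
\newcommand{\Qs}{\mathcal{Q}}
\newcommand{\Os}{\mathcal{O}}
\newcommand{\lfork}{\mathsf{fork}}
\newcommand{\litem}{\mathsf{item}}
\newcommand{\lend}{\mathsf{end}}
\newcommand{\lhead}{\mathsf{head}}
\newcommand{\Fork}{\mathrm{Fork}}
\newcommand{\Row}{\mathrm{Row}}
\newcommand{\Test}{\mathrm{Test}}

\begin{document}

\title[Defining Regular Tree Languages in Chain Logic and PDL]{The Undecidability of Defining Regular Tree Languages in Chain Logic and PDL}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chain logic is monadic second-order logic on trees with set quantifiers
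restricted to subsets of branches. We prove that it is undecidable whether a
regular language of finite trees is definable in chain logic, which refutes a
conjecture of Boja\'nczyk and Michalewski. The same reduction gives
undecidability of three problems about the modal $\mu$-calculus: definability
in propositional dynamic logic (PDL) over finite trees, separability by PDL
over all models, and definability in PDL with the repeat operator over all
models. All these problems are $\Sigma^0_1$-complete, already for outdegree two.
The proof adapts an idea from the lower bounds of Jung and Ko{\l}odziejski for
modal separability. A witness of non-separability is forced to keep many
objects indistinguishable, and these objects synchronize parts of a tiling that
the input formulae cannot compare.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Two decision problems describe the position of a logic $\mathcal L$ inside a
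stronger logic $\mathcal L^+$. In \emph{$\mathcal L$-definability} one asks
whether a given $\mathcal L^+$-formula has an equivalent in $\mathcal L$. In
\emph{$\mathcal L$-separability} one is given two $\mathcal L^+$-formulae and
asks for an $\mathcal L$-formula that holds in all models of the first and in
no model of the second. When $\mathcal L^+$ is the modal $\mu$-calculus $\muML$
and $\mathcal L$ is basic modal logic $\ML$, both problems ask whether
recursion can be removed. Both are decidable, by results of
Otto~\cite{Ott99} and of Jung and Ko{\l}odziejski~\cite{JK26}.

We ask instead whether recursion can be confined to one path at a time. The
modal logic with this kind of recursion is propositional dynamic logic
$\PDL$~\cite{FL79}. Its classical counterpart is Thomas's \emph{chain
logic}~\cite{Tho84}, in which set variables range over sets of nodes that lie
on a common branch.

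\begin{exa}\label{ex:product}
Consider finite binary trees whose leaves carry signs $+1$ and $-1$. The
property ``some leaf at even depth carries $-1$'' is witnessed by one path and
is expressible in $\PDL$. The property ``the product of all signs is $+1$'' is
regular but not expressible in chain logic~\cite{Boj04}. Informally, a sentence
depends on boundedly many witnessing branches, and in a deep balanced tree the
product can be changed away from these branches.\qed
\end{exa}

Whether one can decide which regular languages of finite trees are definable in
these logics is a long-standing question of algebraic language theory. Chain
logic is studied from this point of view in~\cite{Boj04}. Boja\'nczyk, Straubing
and Walukiewicz~\cite{BSW12} characterize both logics by iterated wreath
products of forest algebras, and point out that no effective characterization
is known. Hahn, Krebs and Straubing~\cite{HKS18} give a decidable sufficient
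condition for $\PDL$. Boja\'nczyk and Michalewski~\cite[Section~4]{BM17} derive
a necessary condition for chain logic from tame congruence theory, and
conjecture that definability in chain logic is decidable.

We show that both problems are undecidable. Table~\ref{tab:results} lists the
results. There, $\DPDL$ is $\PDL$ with Streett's repeat operator~\cite{Str82}.

\begin{table}[ht]
\centering
\begin{tabular}{l|c|c|c}
 & finite trees & all models & outdegree $\le d$, $d\ge2$\\ \hline
$\ML$-def.\ and -sep.~\cite{Ott99,JK26} & decidable & decidable & decidable\\
chain logic def. & undecidable & -- & --\\
$\PDL$-def. & undecidable & -- & --\\
$\PDL$-sep. & undecidable & undecidable & undecidable\\
$\DPDL$-def. & undecidable & undecidable & undecidable
\end{tabular}
\caption{The first line is known and the others are proved here. A dash marks a
case that we do not treat.}
\label{tab:results}
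\end{table}

Our starting point is the method behind the lower bounds
in~\cite[Section~6]{JK26}, which has its origin in work on interpolant
existence~\cite{JW21,AJMOW23}. Two formulae are inseparable exactly when, for
every $k$, they have models that look alike at rank $k$. Jung and
Ko{\l}odziejski design formulae for which such models must contain $2^n$ points
that are all bisimilar. Each point checks a small piece of a tiling, and
bisimilarity makes the pieces agree. Thus the indistinguishability of the models
enforces constraints that neither formula expresses.

In~\cite{JK26} the number $n$ is fixed by the input, and the outcome is a
complexity bound. We build a language in which the corresponding number must
grow with $k$. Informally, to hide one sign from chain logic, a tree has to hide
which of $2^w$ sign vectors it uses, for larger and larger $w$. The vectors are
passed from a node to a child through one weighted sum in a finite group. They
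remain hidden only if the child uses the same sequence of weights. This is an
equality test for words of unbounded length, and with it we synchronize the
lines of arbitrarily large tilings. The signs themselves are hidden by
iterated products as in Example~\ref{ex:product}, that is, by the familiar
splitting of a bit into two shares.

Definability is decidable for several weaker logics on finite trees, including
first-order logic with only the child relations~\cite{BS09} and the temporal
logic with $\mathsf{EF}$ and $\mathsf{EX}$~\cite{BW06}. Over all models, $\PDL$
has been characterized inside $\muML$~\cite{CV14} and inside weak chain
logic~\cite{Car15}, but these descriptions are not decision procedures. The
closest negative result is Boja\'nczyk's theorem that separability of regular
tree languages by deterministic tree-walking automata is
undecidable~\cite{Boj17}, which builds on~\cite{Kop16}. It concerns pairs of
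languages, and its proof is different from ours.

Section~\ref{sec:prelims} fixes notation. Section~\ref{sec:reduction} states the
main theorem and describes the reduction from tiling. The two directions of its
correctness are proved in Sections~\ref{sec:no} and~\ref{sec:yes}, which can be
read independently. Section~\ref{sec:final} discusses consequences and limits.

\section{Preliminaries}\label{sec:prelims}

\subsection{Modal Logics}
A \emph{model} is a rooted Kripke structure with one accessibility relation.
Our modal logics are invariant under unravelling, so all models are taken to be
trees. We write $\TT^d$ for the trees of outdegree at most $d$. A tree is
\emph{well-founded} if it has no infinite path. We use $\muML$ with its standard
semantics~\cite{Koz83}, and recall that it can express least solutions of
finite systems of positive equations. The formula $\mu x.\Box x$ defines
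well-foundedness.

Formulae and programs of $\PDL$ are given by
\[
\psi::=a\mid\neg\psi\mid\psi\wedge\psi\mid\langle\alpha\rangle\psi,
\qquad
\alpha::={\downarrow}\mid\psi?\mid\alpha;\alpha\mid\alpha\cup\alpha\mid\alpha^*,
\]
where $a$ is a proposition and $\downarrow$ moves to a successor. The logic
$\DPDL$ adds formulae $\Delta\alpha$, which say that $\alpha$ can be executed
infinitely many times in a row. So $\neg\Delta{\downarrow}$ defines
well-foundedness. Both logics translate effectively into $\muML$. They are
equally expressive over finite trees: an infinite sequence of $\alpha$-steps
eventually stays at one point, and whether $\alpha$ relates a point to itself is
a Boolean combination of the tests in $\alpha$.

The translation of finite automata into regular expressions gives the following.

\begin{lem}\label{lem:kleene}
Let $S$ be a finite set, and let $\alpha_{p,p'}$ and $\theta_p$ be $\PDL$-programs
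and formulae for $p,p'\in S$. For each $p_0\in S$ there is a $\PDL$-formula that
holds at $v_0$ iff there are $(v_1,p_1),\dots,(v_n,p_n)$, $n\ge0$, such that each
$\alpha_{p_i,p_{i+1}}$ leads from $v_i$ to $v_{i+1}$ and $\theta_{p_n}$ holds
at~$v_n$.
\end{lem}

\subsection{Chain Logic}
A \emph{ranked tree} is a finite term over a finite ranked alphabet. It becomes
a model when we read letters as propositions and forget the order of siblings.
A \emph{branch} is a path from the root to a leaf, and a \emph{chain} is a subset
of a branch. Chain logic quantifies over nodes and chains, and has the letters,
the descendant relation and the $i$-th successor relations as predicates. On
unordered trees the last are omitted. Every $\PDL$-formula translates into chain
logic, since a run of a finite automaton along a path can be described by
finitely many chains; see also~\cite{BSW12}.

To count quantifiers we treat nodes as singleton chains. The atomic formulae are
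then $X=\emptyset$, $X\subseteq Y$, $X=\{\text{root}\}$, ``all nodes of $X$ have
letter $a$'', and ``$X,Y$ are singletons related by $R$'', where $R$ is an
$i$-th successor relation or the reflexive descendant relation. We write
$t\equiv_k t'$ if the ranked trees $t,t'$ agree on all sentences of quantifier
rank at most $k$. For a chain $X$ in $t$, the \emph{$k$-type} of $(t,X)$ is the
set of formulae of rank at most $k$, in one fixed free variable, that it
satisfies. We need three standard facts.

\begin{lem}\label{lem:types}
Fix a ranked alphabet and $k\ge 0$.
\begin{enumerate}
\item There are finitely many $k$-types, and all trees are $\equiv_0$-equivalent.
\item $t\equiv_{k+1}t'$ iff the chains of $t$ and of $t'$ realize the same $k$-types.
\item Replacing a subtree disjoint from $X$ by a $\equiv_k$-equivalent tree
preserves the $k$-type of $(t,X)$. In particular, $\equiv_k$ is a congruence.
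\end{enumerate}
\end{lem}
For~(3), in the Ehrenfeucht--Fra\"iss\'e game Duplicator copies each chain outside
the subtree and follows her winning strategy inside. The result is a chain
because the inner strategy preserves emptiness.

\subsection{Tilings}
A \emph{tiling system} is a triple $\mathcal T=(T,H,V)$ with $T$ finite and
$H,V\subseteq T^2$. A tiling of a subset of $\mathbb Z^2$ is a map $\tau$ into
$T$ with $(\tau(i,a),\tau(i+1,a))\in H$ and $(\tau(i,a),\tau(i,a+1))\in V$
wherever both values are defined. By compactness, $\mathcal T$ tiles the plane
iff it tiles every finite square. The set of systems that do not tile the plane
is $\Sigma^0_1$-complete~\cite{Ber66}.

\section{The Reduction}\label{sec:reduction}

\begin{thm}\label{thm:main}
The following problems are $\Sigma^0_1$-complete, and hence undecidable:
\begin{enumerate}
\item definability of a regular language of finite ranked trees in chain logic,
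even if all letters have arity at most two;
\item definability of a $\muML$-formula in $\PDL$, and in chain logic, over finite trees;
\item $\PDL$-separability and $\DPDL$-definability of $\muML$-formulae, over all
models and over finite trees.
\end{enumerate}
Items~(2) and~(3) remain true inside $\TT^d$ for every $d\geq2$.
\end{thm}

One construction serves all cases.

\begin{prop}\label{prop:reduction}
From a tiling system $\mathcal T$ one can compute an alphabet $\Sigma$ with
arities at most two, and $\muML$-formulae $\varphi_+,\varphi_-$ that have only
well-founded models and no common model, such that:
\begin{enumerate}
\item if $\mathcal T$ does not tile the plane, then $\varphi_+$ is equivalent
over well-founded models to a $\PDL$-formula $\psi$;
\item if $\mathcal T$ tiles the plane, then for every $k$ there are ranked trees
$t_+\models\varphi_+$ and $t_-\models\varphi_-$ over $\Sigma$ with $t_+\equiv_k t_-$.
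\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each problem is in $\Sigma^0_1$, because a candidate definition or separator can
be checked with tree automata. For hardness we use the input $\varphi_+$, the
pair $\varphi_+,\varphi_-$, or the effectively regular language of ranked trees
that satisfy $\varphi_+$.

If there is no tiling, then $\psi$ defines $\varphi_+$ over finite trees and
separates $\varphi_+$ from $\varphi_-$ over all models. Also,
$\psi\wedge\neg\Delta{\downarrow}$ defines $\varphi_+$ over all models. If there
is a tiling, any of the requested definitions or separators would yield a
sentence of chain logic that is true in all the trees $t_+$ and false in all the
trees $t_-$. This fails when $k$ is the rank of that sentence.
\end{proof}

We now fix $\mathcal T=(T,H,V)$ and construct $\varphi_+$ and $\varphi_-$.

\subsection{Steps, Questions and Lines}
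Take a new symbol $\#$ and identify $D=T\cup\{\#\}$ with $\{1,\dots,m\}$. Let
$G=\mathbb Z/(2m+1)\mathbb Z$. Elements of $D$ are called \emph{steps}, and
$+1,-1$ are called \emph{signs}. A \emph{question} is an element $P=(q,d)$ of
$\Qs=G\times D$. It stands for the set
\[[P]=\{q-d,\;q+d\}\subseteq G.\]
Since $2$ is invertible in $G$, this set has two elements and determines $q$
and $d$. Therefore
\begin{equation}\label{eq:meet}
P\neq P'\quad\text{implies}\quad |[P]\cap[P']|\le1 .
\end{equation}

A word $\gamma\in D^w$ is an \emph{$a$-line} if it consists of $a$ copies of $\#$
followed by tiles, and consecutive tiles are related by $H$. A word
$\delta\in D^w$ \emph{follows} $\gamma$ if, for some $a<w$, $\gamma$ is an
$a$-line, $\delta$ is an $(a+1)$-line, and $(\gamma_i,\delta_i)\in V$ for
$a+1<i\le w$.

\subsection{Heads and Instances}
Our trees encode expressions whose operations take lists of arguments. The
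alphabet $\Sigma$ consists of a nullary letter $\lend$, a binary letter $\litem$,
unary \emph{cell letters} from $D\times D$, and unary \emph{head letters}. One
head letter is $\lfork$. The others are \emph{row letters}. A row letter records
a \emph{kind}, which is one of \emph{open}, \emph{closed}, \emph{check} and
\emph{last}, and a \emph{base} $b\in G$. If the kind is not open, it also
records a sign. We call a point a head, fork, row, cell or item according to its
letter.

A model is \emph{well-formed} if it is well-founded, every point has exactly one
letter, and:
\begin{itemize}
\item points labelled $\lend$ have no successors;
\item heads and cells have at least one successor, and none that is a head;
\item items have a successor that is a head and a successor that is not.
\end{itemize}
An \emph{instance} of a head $v$ is a path from $v$ to a point labelled $\lend$
that meets no other head, together with one head successor for each item on the
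path. The chosen heads are the \emph{children} of the instance. Every initial
part of such a path extends to an instance. In a well-formed ranked tree each
head has exactly one instance. Several instances arise only because modal
formulae cannot forbid additional successors.

\subsection{Values}
We define by well-founded induction when a head $v$ of a well-formed model is
\emph{valid} with \emph{value} $(s(v),z(v))=(s,z)\in G\times\{\pm1\}$. We require
that, in every instance of $v$, all children are valid and the conditions below
hold.

\smallskip\noindent\emph{Forks.} The path reads $\lfork\;\litem\;\litem\;\lend$,
and the children are rows with values $(s,z_1)$ and $(s,z_2)$ such that
$z=z_1z_2$.

\smallskip\noindent\emph{Rows.} Let $\Os=G\times G\times\{\pm1\}$. After the row
letter, with base $b$, the path reads
\[
[\litem]\;\;[\litem]\;\;I_0\;(\gamma_1,\delta_1)\;I_1\;\cdots\;
(\gamma_w,\delta_w)\;I_w\;\;\lend
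\]
for some \emph{length} $w\ge0$. The first bracketed item carries the \emph{push
child} and is present iff the row is open. The second carries the \emph{test
child} and is present iff the kind is open or check. Each \emph{group} $I_j$
consists of $|\Qs\times\Os|$ items. Their children are the \emph{ports}
$c_{j,Q,o}$ of \emph{index} $j$, for $(Q,o)\in\Qs\times\Os$ in a fixed order.
The final group $I_w$ is omitted unless the row is open.

Moreover, there must be signs $x_1,\dots,x_w$ with the following properties. For
$0\le j\le w$ put
\[
h_j=b+\sum_{i>j}x_i\gamma_i,\qquad h'_j=\sum_{i>j}x_i\delta_i,\qquad o_j=(h_j,h'_j,z),
\]
and call a port $c_{j,Q,o}$ \emph{faithful} if $j\ge1$ and $h_{j-1}\in[Q]$.
\begin{description}
\item[(R1)] $s=h_0$. If the row is not open, $z$ is the sign recorded in its letter.
\item[(R2)] Each port $c=c_{j,Q,o}$ is a fork, and $z(c)=+1$ iff $o=o_j$.
\item[(R3)] Ports $c$ of index $0$ have $s(c)=0$, and faithful ports have $s(c)=s$.
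\item[(R4)] The push child, if present, is a fork with value $(s+z,z)$.
\item[(R5)] The test child $c$, if present, is a row of kind check or last with $s(c)=h_0'$.
\item[(R6)] In an open row, $\delta$ is a $0$-line. In a check row, $\delta$
follows $\gamma$. In a last row, $\gamma=\#^w$.
\end{description}

A head has at most one value. For a fork this is clear by induction. For a row,
the group $I_0$ determines $o_0$ by~(R2), and if $I_0$ is omitted then the value
is recorded in the row letter.

These conditions do not compare the word $\delta$ of a row with the word $\gamma$
of its test child, not even their lengths. A mismatch between the two is
allowed. Its effect, shown in Section~\ref{sec:no}, is to give information away
to $\PDL$.

\subsection{The Formulae}
The \emph{profile} of a valid head is its letter together with its value. For
every possible profile $a$ we can compute a deterministic word automaton
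$\mathcal D_a$ with the following task. It reads the letters of an instance,
each $\litem$ paired with a profile for its child, and checks the conditions for
the head to have profile $a$. Indeed, a nondeterministic automaton can guess the
$x_j$ while storing only $o_0,o_{j-1},o_j$, and (R6) is a regular condition.

Let $\lhead$ be the disjunction of the head letters. Take variables $X_a$ for
profiles and $Y_p$ for the states $p$ of these automata, and write $p\cdot f$ for
transitions. Consider the equations $X_a=\lhead\wedge Y_{p_a}$, where $p_a$ is
the initial state of $\mathcal D_a$, and
\begin{align*}
Y_p={}&\eta_p\vee\bigvee_{f\text{ unary}}(f\wedge\Box Y_{p\cdot f})\\
&\vee\bigvee_{S}\Big(\litem\wedge\Box\big(\lhead\to\bigvee_{a\in S}X_a\big)
\wedge\Box\big(\neg\lhead\to\bigwedge_{a\in S}Y_{p\cdot(\litem,a)}\big)\Big).
\end{align*}
Here $S$ ranges over sets of profiles, and $\eta_p$ is $\lend$ if $p\cdot\lend$ is
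accepting and $\bot$ otherwise. In a well-formed model, well-founded induction
and uniqueness of values show that the least solution for $X_a$ is the set of
valid heads with profile $a$. Well-formedness is itself expressible in $\muML$.
So we can compute formulae
\[
\varphi_\pm:\quad\text{``the model is well-formed and its root is a valid fork with value $(0,\pm1)$''.}
\]
They have only well-founded models and no common model.

\section{The Case without a Tiling}\label{sec:no}

We prove Proposition~\ref{prop:reduction}(1). Suppose that $\mathcal T$ does not
tile the $n\times n$ square, and put $B=2n$. Our aim is to compute the value of
every valid head in $\PDL$.

The idea is as follows. Suppose we know $s$ for an open row and want its sign
$z$. We put the question $(s,1)$ to the push child: is its first component $s-1$
or $s+1$? A search along paths may answer this. If the search finds nothing, we
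learn that the two rows under the push child have $h_1=s$ and $\gamma_1=1$. We
then try to find their signs in the same way, using $h_1$ in place of $h_0$. Each
unanswered question fixes one more step in a row and in the whole sequence of
its test children. At an open row, $B$ unanswered questions would exhibit a
tiled square, so the process stops after boundedly many rounds.

\subsection{Answers and Signs}
For valid heads $v$, questions $P$ and $e\in G$ we define
\[
\Ans_k(v,P)\subseteq\{\pm1\}\quad(1\le k\le B),\qquad
\Sgn_k(v,e)\in\{\pm1\}\quad(1\le k\le B+1),
\]
in the order $\Sgn_{B+1},\Ans_B,\Sgn_B,\dots,\Ans_1,\Sgn_1$.

\smallskip\noindent\emph{Signs.} Every instance of $v$ proposes a sign, and
$\Sgn_k(v,e)$ is the largest proposal.
\begin{itemize}
\item A row that is not open proposes its recorded sign.
\item An open row with push child $c$ proposes $+1$ if $k=B+1$. If $k\le B$, it
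proposes the largest element of $\Ans_k(c,(e,1))$, or $\Sgn_{k+1}(c,e)$ if this
set is empty.
\item A fork with children $c_1,c_2$ proposes $\Sgn_k(c_1,e)\cdot\Sgn_k(c_2,e)$.
\end{itemize}
The children of a fork are rows, so the last clause is not iterated.

\smallskip\noindent\emph{Answers.} Given $k$ and $P=(q,d)$, every instance of $v$
has an \emph{agenda} and a \emph{verdict}. The agenda is a list of pairs $(c,P')$
of a child and a question. The verdict is a set of signs. Call an entry $(c,P')$
\emph{answered} if $\Ans_k(c,P')\ne\emptyset$. The instance \emph{contributes}
$\Ans_k(c,P')$ for the first answered entry, or its verdict if no entry is
answered. We let $\Ans_k(v,P)$ be the union of the contributions of all
instances. This is a well-founded recursion.

For a fork the agenda is $(c_1,P),(c_2,P)$ and the verdict is empty. For a row of
length $w<k$ the agenda is empty and the verdict is $\{\xi\mid q+\xi d=b\}$. For
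a row of length $w\ge k$ we proceed in two stages.
\begin{description}
\item[Stage 1] For $j=k,\dots,\min(w,B)$ in turn, we form a guess
$\hat o_j=(\hat h_j,\hat h'_j,\hat z_j)$. If $I_j$ is omitted, the guess is
$(b,0,z)$ with $z$ the recorded sign. Otherwise let
\[
\Qs_j=\{P\}\ \text{ if $j=k$},\qquad
\Qs_j=\{Q\mid \hat h_{j-1}\in[Q]\}\ \text{ if $j>k$}.
\]
This set is nonempty. Append $(c_{j,Q,o},P)$ to the agenda for all
$Q\in\Qs_j$ and $o\in\Os$. Let $\hat o_j$ be the first $o$ such that
$\Sgn_{k+1}(c_{j,Q,o},q)=+1$ for some $Q\in\Qs_j$, or a fixed default if there is
none.
\item[Stage 2] If $(\hat h_k,\gamma_k)\neq P$, the verdict is
$\{\xi\mid q+\xi d\in[(\hat h_k,\gamma_k)]\}$. Otherwise the verdict is empty,
and we append the push child with question $(q+\hat z_k,d)$ and the test child
with question $(\hat h'_k,\delta_k)$, as far as these children are present.
\end{description}

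\subsection{Correctness}
A \emph{ladder of height $k$} at a valid head $v$ is a sequence of questions
$P_i=(q_i,d_i)$, $1\le i\le k\le B$, such that $q_{i-1}\in[P_i]$ for all $i$,
where $q_0=s(v)$. We allow $k=0$. For $k\ge1$, its \emph{last sign} is the unique
$\xi$ with $q_{k-1}=q_k+\xi d_k$, and its \emph{prefix} is $P_1,\dots,P_{k-1}$.
The ladder is \emph{silent} at $v$ if $\Ans_i(v,P_i)=\emptyset$ for all $i\le k$.
For each instance of a valid row we fix signs $x_j$ as in the definition of
validity.

\begin{lem}\label{lem:sound}
Let $P_1,\dots,P_k$ be a ladder at a valid head $v$.
\begin{enumerate}
\item If $k\ge1$, the prefix is silent and the last sign is $\xi$, then
$\Ans_k(v,P_k)\subseteq\{\xi\}$.
\item If the ladder is silent and $v$ is a row, then in every instance of $v$:
\begin{enumerate}
\item $k\le w$, and $P_i=(h_i,\gamma_i)$ for $1\le i\le k$;
\item the ladder is silent at every faithful port of index $j$ with $k<j\le B$;
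\item $(h_i+z,\gamma_i)_{1\le i\le k}$ is a silent ladder at the push child, if present;
\item $(h'_i,\delta_i)_{1\le i\le k}$ is a silent ladder at the test child, if present.
\end{enumerate}
\item If the ladder is silent, then $\Sgn_{k+1}(v,q_k)=z(v)$.
\end{enumerate}
\end{lem}

\begin{proof}
We use well-founded induction on $v$.

Let $v$ be a fork. The set $\Ans_i(v,P)$ is contained in the union of the sets
$\Ans_i(c,P)$ over the children $c$ of all instances, and it is empty only if all
these sets are. Every child has $s(c)=s(v)$. So (1) and (3) follow from the
induction hypothesis.

Let $v$ be a row. We first prove (1) and (2) by induction on $k$. For $k=0$ they
are trivial. Let $k\ge1$, assume that the prefix is silent, and fix an instance.
We show that it contributes $\{\xi\}$ or $\emptyset$ to $\Ans_k(v,P_k)$, and that
(a)--(d) hold in the second case.

By (2) for the prefix and by (R1), we have $k-1\le w$ and $q_{k-1}=h_{k-1}$. If
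$w=k-1$, then $q_{k-1}=b$ and the contribution is $\{\xi\}$. So assume $w\ge k$.

We go through Stage~1 and show that all guesses are correct as long as no entry
is answered. If $I_j$ is omitted, then $j=w$ and $\hat o_j=o_j$. Otherwise the
ports of index $j$ on the agenda are faithful. For $j=k$ this is because
$h_{k-1}=q_{k-1}\in[P_k]$, and for $j>k$ because $\hat h_{j-1}=h_{j-1}$. By~(R3),
$P_1,\dots,P_k$ is a ladder at each of these ports $c$, and its prefix is silent
there by (2b) for $k-1$. By (1) for $c$, we get $\Ans_k(c,P_k)\subseteq\{\xi\}$.
If one of these entries is answered, the contribution is $\{\xi\}$ and we are
done. If none is, the whole ladder is silent at these ports. Then (3) for $c$
gives $\Sgn_{k+1}(c,q_k)=z(c)$, and (R2) gives $\hat o_j=o_j$.

Suppose now that no entry of Stage~1 is answered. If $(h_k,\gamma_k)\ne P_k$,
then the sets of both questions contain $h_{k-1}=q_{k-1}$. By~\eqref{eq:meet}
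they have no other common element, so the contribution is $\{\xi\}$. If
$(h_k,\gamma_k)=P_k$, then $x_k=\xi$. By (R4) and (R5), the sequences in (c) and
(d) are ladders at the push and test child. They have last sign $x_k$, and their
prefixes are silent by (2) for $k-1$. Their last questions are the ones appended
in Stage~2. By (1) for these children, the contribution is $\{\xi\}$ or
$\emptyset$.

Thus the contribution is empty only when $w\ge k$, $P_k=(h_k,\gamma_k)$ and no
entry is answered. In that case all guesses are correct, so every faithful port
of index $k<j\le B$ is on the agenda. This gives (a)--(d), and completes the
proof of (1) and~(2).

For (3), a row that is not open is covered by (R1). Let $v$ be open and $k<B$,
and take any instance, with push child $c$. Extend the silent ladder in (2c) by
the question $(q_k,1)$. Since $q_k=h_k$, this is a ladder at $c$ with last sign
$z=z(v)$. By (1) for $c$ we have $\Ans_{k+1}(c,(q_k,1))\subseteq\{z\}$. If this
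set is empty, the extended ladder is silent, and (3) for $c$ gives
$\Sgn_{k+2}(c,q_k)=z(c)=z$. In both cases the instance proposes~$z$.

It remains to show that an open row $v_0=v$ has no silent ladder of height $B$.
Suppose it has one. Choose an instance of $v_0$, let $v_1$ be its test child,
choose an instance of $v_1$, and continue while there is a test child. Let
$\gamma^a,\delta^a$ be the words of the instance of $v_a$. Item~(2) is available
for all $v_a$. By (2d) and (2a), every $v_a$ has a silent ladder of height $B$,
its instance has length at least $B$, and
\[
\gamma^{a+1}_i=\delta^a_i\qquad\text{for }1\le i\le B.
\]
By (R6), $\delta^0$ is a $0$-line. Suppose $v_{a+1}$ exists and $\delta^a$ is an
$a$-line with $a<B$. Then $\gamma^{a+1}$ begins with exactly $a$ copies of $\#$
and then a tile. So $v_{a+1}$ is a check row, $v_{a+2}$ exists, and
$\delta^{a+1}$ is an $(a+1)$-line that follows $\gamma^{a+1}$. Consequently
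$(i,a)\mapsto\delta^a_i$, for $n<i\le 2n$ and $0\le a<n$, tiles an $n\times n$
square. This contradicts the choice of $n$.
\end{proof}

\subsection{Construction of the Definition}

\begin{lem}\label{lem:pdl}
For all $k,P,e,\xi$ there are $\PDL$-formulae that express $\xi\in\Ans_k(v,P)$
and $\Sgn_k(v,e)=\xi$ at every valid head $v$.
\end{lem}

\begin{proof}
The \emph{front} of an instance is its part up to the $(B+1)$-th cell, or the
whole instance if there is no such cell. Fronts at valid heads have bounded
length. Consider a condition on the letters of a front and on the truth of
finitely many $\PDL$-formulae at its children. That some instance satisfies the
condition is expressed by a finite disjunction of nested diamonds. There is also
a program that leads from a head to the $i$-th child of exactly those instances.
It is a finite union of programs, each of which walks to the $i$-th item while
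testing letters and earlier children, tests for the rest of the front, and moves
to a suitable head successor.

We follow the order of the definitions. The observation applies directly to
$\Sgn_k$, first for rows and then for forks.

For $\Ans_k$, the agenda and verdict of an instance depend only on $P$, the
letters of the front, and $\Sgn_{k+1}$ at its children. So there are programs
$\alpha_{P,P'}$ leading from $v$ to $c$ iff $(c,P')$ is on the agenda for $P$ of
some instance of $v$. There are also formulae $\theta_P$ saying that some
instance has a nonempty verdict for $P$. By well-founded induction,
$\Ans_k(v,P)\ne\emptyset$ iff finitely many $\alpha$-steps lead from $(v,P)$ to a
pair $(v',P')$ with $\theta_{P'}$ true at $v'$. By Lemma~\ref{lem:kleene}, being
answered is expressible.

We can now refine these programs and formulae. Let $\alpha'_{P,P'}$ require that
$(c,P')$ is the first answered entry. Let $\theta'_{P,\xi}$ say that some
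instance has no answered entry and has $\xi$ in its verdict. The same argument
with $\alpha'$ and $\theta'$ expresses $\xi\in\Ans_k(v,P)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}(1)]
Let $c$ be a port of index $0$ of a valid row. Then $s(c)=0$, and
Lemma~\ref{lem:sound}(3) for the empty ladder gives $z(c)=\Sgn_1(c,0)$. By (R2)
and Lemma~\ref{lem:pdl}, we can therefore read off $o_0$, and with it the value of
the row, in $\PDL$. If $I_0$ is omitted, the value is in the row letter. The
value of a fork is obtained from those of its children. Resolving ties and
missing values by a fixed rule, we get $\PDL$-formulae that assign one
\emph{candidate profile} to every head, and assign the true profile to every
valid head.

Let $\psi$ say the following. All points satisfy the local conditions of
well-formedness. The root is a head with candidate profile $(\lfork,(0,+1))$.
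Finally, no head with candidate profile $a$ has an instance that $\mathcal D_a$
rejects when the children are given their candidate profiles. The existence of
such an instance is expressible by Lemma~\ref{lem:kleene}, with the states of
$\mathcal D_a$ as $S$.

In a model of $\varphi_+$ all heads are valid, so $\psi$ holds. Conversely, in a
well-founded model of $\psi$, induction shows that every head is valid with its
candidate profile, so $\varphi_+$ holds.
\end{proof}

\section{The Case with a Tiling}\label{sec:yes}

We prove Proposition~\ref{prop:reduction}(2). Let $\tau$ tile the plane. The trees
$t_+$ and $t_-$ will have the same shape, and will differ only in the signs
recorded in closed rows. We give every sign a \emph{level}. A fork splits a sign
into two factors of the next lower level, and only signs of level $0$ are
recorded. A row keeps signs of different levels in different cells. This needs
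rows of unbounded length, and $\tau$ supplies their test children.

\subsection{Schemes}
A \emph{scheme} is a ranked tree in which the signs of closed rows are left
blank. Each head of our schemes has a base $b$, a word $\gamma\in D^w$, and a
sequence of levels $\lambda=(\lambda_1,\dots,\lambda_{w+1})$. It will also receive
signs $(x_1,\dots,x_w,z)$, where $x_i$ has level $\lambda_i$ and $z$ has level
$\lambda_{w+1}$. For $0\le a\le w$ let
$u^a=\#^a\,\tau(a+1,a)\cdots\tau(w,a)$. There are three forms.
\begin{itemize}
\item $\Fork(b,\gamma,\lambda)$, for $\lambda_1>\dots>\lambda_w\ge\lambda_{w+1}\ge1$,
is a fork of \emph{level} $\lambda_{w+1}$. Its children are two copies of
$\Row(b,\gamma,(\lambda_1,\dots,\lambda_w,\lambda_{w+1}-1))$.
\item $\Row(b,\gamma,\lambda)$, for $\lambda_1>\dots>\lambda_{w+1}\ge0$, is an open
row with $\delta=u^0$ if $\lambda_{w+1}\ge1$. Otherwise it is a closed row with
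$\delta=\gamma$.
\item $\Test_a(\lambda)$, for $\lambda_1>\dots>\lambda_{w+1}=0$ and $0\le a\le w$,
is a row with base $0$, recorded sign $+1$ and $\gamma=u^a$. For $a<w$ it is a
check row with $\delta=u^{a+1}$. For $a=w$ it is a last row with $\delta=\gamma$.
\end{itemize}

The following table gives the children of a row of either form, and the signs
they receive when the row has signs $(x_1,\dots,x_w,z)$. We write
$\chi(E)=+1$ if $E$ holds and $\chi(E)=-1$ otherwise. The elements $h_j,o_j$ are
computed as in Section~\ref{sec:reduction}. In the second line $j\ge1$. In the
last line, $a'=0$ below an open row and $a'=a+1$ below $\Test_a$.
\begin{center}\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|l|l}
child & scheme & signs\\ \hline
$c_{0,Q,o}$ & $\Fork(0,\varepsilon,(\lambda_1))$ & $\chi(o=o_0)$\\
$c_{j,(q,d),o}$ & $\Fork(q,\gamma_1\cdots\gamma_{j-1}d,(\lambda_1,\dots,\lambda_{j+1}))$
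 & $x_1,\dots,x_{j-1},\chi(h_{j-1}=q+d),\chi(o=o_j)$\\
push & $\Fork(b,\gamma_1\cdots\gamma_w1,(\lambda_1,\dots,\lambda_{w+1},\lambda_{w+1}))$
 & $x_1,\dots,x_w,z,z$\\
test & $\Test_{a'}(\lambda_1,\dots,\lambda_w,0)$ & $x_1,\dots,x_w,+1$
\end{tabular}
\end{center}
All these forks have level at least $1$, because a row with $\lambda_{w+1}=0$ has
neither ports of index $w$ nor a push child. Let $S_N$ be the scheme generated by
$\Fork(0,\varepsilon,(N))$.

A \emph{choice} $r$ assigns a sign to every fork. A fork $u$ with signs
$(x_1,\dots,x_w,z)$ passes $(x_1,\dots,x_w,r(u))$ to its first child and
$(x_1,\dots,x_w,z\cdot r(u))$ to its second. So a sign for the root of $S_N$ and a
choice determine all signs. We fill each blank with the sign $z$ of its row.

\begin{lem}\label{lem:scheme}
For $N\ge1$ the scheme $S_N$ is finite. For every choice, the tree obtained with
root sign $\pm1$ satisfies $\varphi_\pm$.
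\end{lem}

\begin{proof}
The level sequences of rows are strictly decreasing and bounded by $N$, so there
are finitely many. Pad them on the right with $\infty$ and order them
lexicographically. The sequence decreases when we pass from a row, through a port
or the push child, to the next row. It also decreases from an open row to its
test child. From $\Test_a$ to $\Test_{a+1}$ it stays the same, and this happens at
most $w$ times in succession. Hence $S_N$ is finite.

By induction from the leaves, every head is valid with value
$(b+\sum_i x_i\gamma_i,\,z)$. This is immediate for forks. For a faithful port
$c_{j,(q,d),o}$ we have $q+\chi(h_{j-1}=q+d)\,d=h_{j-1}$, so its first component
is $h_{j-1}+\sum_{i<j}x_i\gamma_i=h_0$. This gives (R3). Conditions (R1), (R2),
(R4) and (R5) can be read off the table, and (R6) holds because $\tau$ is a
tiling.
\end{proof}

\subsection{Zones}
The rest of the proof uses only the following properties of schemes.
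\begin{description}
\item[(S1)] A sign of level $\ell$ at a child of a row is a function of the signs
of level at most $\ell$ at that row.
\item[(S2)] At a child of a fork of level $\ell$, the sign $z$ has level $\ell-1$.
All other signs are copied from the fork with their levels, which are at least $\ell$.
\item[(S3)] From a fork to the next fork on a branch, the level drops by at most one.
\item[(S4)] Blanks occur only at children of forks of level $1$.
\end{description}
For (S1), note that $h_{j-1}$ depends only on $x_j,\dots,x_w$, and $o_j$ only on
$x_{j+1},\dots,x_w,z$. For (S3), the level of the next fork is a member of the
level sequence of a child of the first, and (S2) applies. The other two
properties hold by definition.

Let $u$ be a fork of level $\ell$. Its \emph{exits} are the topmost forks of level
at least $\ell$ strictly below $u$. Its \emph{zone} $Z(u)$ is the subtree of $u$
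without the subtrees of the exits. If $y$ is a fork in $Z(u)$, then
$Z(y)\subseteq Z(u)$.

\begin{lem}\label{lem:zones}
Let $u$ be a fork of level $\ell$.
\begin{enumerate}
\item Let $c$ be a child of $u$, and let $Z$ be the part of $Z(u)$ in the subtree
of $c$. The blanks in $Z$ and the signs $z(y)$ of the forks $y\in Z$ depend only
on $z(c)$ and on the choice at the forks in $Z$.
\item Let $1\le N<\ell$. The zones of the forks of level $N$ in $Z(u)$ are
pairwise disjoint. Together they contain all blanks of $Z(u)$ and all forks of
level at most $N$ in $Z(u)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By (S2), the only sign of level below $\ell$ at $c$ is $z(c)$. All forks in $Z$
have level below $\ell$. Going downwards with (S1) and (S2), we see that the
stated data determine every sign of level below $\ell$ in $Z$.

(2) If one fork of level $N$ is below another, it is at or below an exit of the
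other. This gives disjointness. Let $y\in Z(u)$ be a fork of level at most $N$.
By (S3), the last fork of level at least $N$ on the path from $u$ to $y$ has level
exactly $N$. Its zone contains $y$ and the children of $y$. The claim about
blanks follows by (S4).
\end{proof}

A \emph{filling} of $Z(u)$ is a pair $(z,r)$ of a sign $z$ for $u$ and a choice $r$
on the forks of $Z(u)$. By Lemma~\ref{lem:zones}(1) it determines the blanks of
$Z(u)$ and the signs $z(y)$ of its forks, whatever happens outside the zone. It
induces a filling of $Z(y)$ for every fork $y\in Z(u)$. If ranked trees are
attached in place of the exits, each filling yields a ranked tree, and all these
trees have the same nodes.

\subsection{Hiding the Sign}

\begin{lem}\label{lem:hide}
For every $k$ there is $N\ge1$ with the following property. Let $u$ be a fork of
level $N$ in any scheme $S_M$, and attach arbitrary ranked trees over $\Sigma$ at
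its exits. Then there are fillings $(+1,r^+)$ and $(-1,r^-)$ of $Z(u)$ that yield
$\equiv_k$-equivalent trees.
\end{lem}

\begin{proof}
For $k=0$ take $N=1$. Suppose $N$ works for $k$. Choose $K\ge1$ such that there
are fewer than $2^K$ $k$-types. We show that $N+K$ works for $k+1$.

Let $u$ have level $N+K$, with trees attached at its exits. Let $U$ be the set of
forks of level $N$ in $Z(u)$, and $U^+$ the set of those of higher level. Let $W$
consist of $U$, $U^+$ and the exits of $u$. We define a tree $t(y)$ for each
$y\in W$, from the bottom up.
\begin{itemize}
\item For an exit $y$ of $u$, let $t(y)$ be the attached tree.
\item For $y\in U^+$, the topmost forks $y'$ strictly below $y$ belong to $W$ by
(S3), and there is no blank between $y$ and them by (S4). Obtain $t(y)$ by
attaching the trees $t(y')$.
\item For $y\in U$, the exits $y'$ of $y$ belong to $W$. Attach the trees $t(y')$.
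The induction hypothesis gives fillings $(+1,r_y^+)$ and $(-1,r_y^-)$ of $Z(y)$
that yield $\equiv_k$-equivalent trees. Let $t(y)$ be one of these trees.
\end{itemize}
For $v\in U\cup U^+$, call a filling of $Z(v)$ \emph{normal} if it induces one of
the two selected fillings on $Z(y)$ for every $y\in U\cap Z(v)$. Normal fillings
exist: the zones $Z(y)$ are disjoint and $z(y)$ depends only on choices above $y$,
so we can fill them from the top down. By Lemma~\ref{lem:types}(3) and induction
from the bottom up,
\begin{equation}\label{eq:fixed}
\text{in every normal filling of $Z(u)$, the subtree at $y\in W$ is $\equiv_k t(y)$.}
\end{equation}
Below, branches are taken in the common shape of the trees yielded by fillings
of $Z(u)$.

\begin{clm}\label{clm:branch}
Let $t,t'$ come from normal fillings of $Z(u)$ that agree on $z(y)$ for all
$y\in U$ on a branch $\pi$. Then $(t,X)$ and $(t',X)$ have the same $k$-type for
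every $X\subseteq\pi$.
\end{clm}

The two fillings coincide on $Z(y)$ for every $y\in U$ on $\pi$. By
Lemma~\ref{lem:zones}(2), every blank on $\pi$ lies in such a zone, so the letters
on $\pi$ agree. Now let $p$ be a node outside $\pi$ whose predecessor is on $\pi$.
If $p$ lies in an attached tree, its subtrees in $t$ and $t'$ are equal. Otherwise
cut the subtree of $p$ at the topmost nodes of $W$. A blank in the remaining top
part lies in a zone $Z(y)$ with $y\in U$ strictly above $p$, and such a $y$ is on
$\pi$. Hence the top parts are equal, and by~\eqref{eq:fixed} the subtrees at $p$
are $\equiv_k$-equivalent. The claim follows by applying
Lemma~\ref{lem:types}(3) to every such $p$.

\begin{clm}\label{clm:flip}
Let $v\in U\cup U^+$ have level $N+i$, and let $\Pi$ be a set of fewer than $2^i$
branches through $v$. For every normal filling $(z,r)$ of $Z(v)$ there is a normal
filling $(-z,r')$ that agrees with it on $z(y)$ for all $y\in U\cap Z(v)$ on
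branches from $\Pi$.
\end{clm}

We use induction on $i$. For $i=0$ the set $\Pi$ is empty, and we take the other
selected filling. Let $i\ge1$. Some child $c$ of $v$ lies on fewer than $2^{i-1}$
branches from $\Pi$. Choose $r'(v)$ so that the other child keeps its sign, and
keep all choices below that child. By Lemma~\ref{lem:zones}(1), no sign $z(y)$ in
$Z(v)$ changes on that side.

By Lemma~\ref{lem:zones}(2), the forks of $Z(v)$ below $c$ are partitioned by the
zones of the forks $v'$ of level $N+i-1$ among them. Treat these $v'$ from the top
down. When we reach $v'$, all choices above it are fixed, and so is its new sign
$z(v')$. If this is the old sign, keep the old filling of $Z(v')$. Otherwise apply
the induction hypothesis to the old filling and to the branches of $\Pi$ through
$v'$, of which there are fewer than $2^{i-1}$. In both cases the new filling of
$Z(v')$ is normal and preserves the required signs. Every $y\in U\cap Z(v)$ below
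$c$ lies, with its zone, in one of the $Z(v')$. This proves the claim.

To finish, choose a normal filling of $Z(u)$ whose tree $t$ realizes an
inclusion-maximal set of $k$-types. For each of these types choose a chain that
realizes it and a branch containing that chain. This gives fewer than $2^K$
branches. Claim~\ref{clm:flip} for $v=u$ gives a normal filling with the opposite
sign; let $t'$ be its tree. By Claim~\ref{clm:branch}, $t'$ realizes all $k$-types
realized in $t$. By maximality it realizes no others. Hence $t\equiv_{k+1}t'$ by
Lemma~\ref{lem:types}(2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}(2)]
Given $k$, take $N$ from Lemma~\ref{lem:hide}. All forks of $S_N$ other than the
root have level below $N$, so the zone of the root is the whole scheme. The lemma
gives $\equiv_k$-equivalent trees $t_+,t_-$ with root signs $+1,-1$. By
Lemma~\ref{lem:scheme} they satisfy $\varphi_+$ and $\varphi_-$.
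\end{proof}

\section{Final Discussion}\label{sec:final}

One can decide whether recursion can be removed from a $\muML$-formula, but over
finite trees one cannot decide whether it can be confined to paths. Outdegree two
is the exact threshold, since every regular language of finite words is
$\PDL$-definable.

\subsection{Size of Definitions}
Modal separators of $\muML$-formulae, when they exist, can be found of elementary
size~\cite{JK26}. For the problems in Theorem~\ref{thm:main}, no computable
function of the input bounds the size of a smallest definition or separator.
Otherwise one could decide them by checking finitely many candidates. The same
argument applies to the quantifier rank of definitions in chain logic.

\subsection{Algebraic Characterizations}
The wreath product characterizations of $\PDL$ and chain logic in~\cite{BSW12}
cannot be made effective. More generally, the regular tree languages outside
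chain logic do not form a recursively enumerable set. So they cannot be described
by any recursively enumerable list of checkable forbidden patterns in the
syntactic algebra.

\subsection{Open Problems}
Our definition $\psi$ is correct only on well-founded models, and $\PDL$ cannot
express well-foundedness. For this reason the paper makes no claim about
$\PDL$-definability over all models, or about weak chain logic on infinite trees.
Nor does Theorem~\ref{thm:main} apply to logics that cannot run arbitrary finite
automata along paths. Finally, our reduction needs more automaton states as the
tiling system grows. It would be interesting to find natural classes of automata,
beyond those in~\cite{HKS18}, for which definability in chain logic is decidable.

\end{document}
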